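# Power sums, Sylvester–Gallai configurations and directions in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Sylvester–Gallai configuration of rank $r\ge4$ over a field of characteristic $p$ has at least $(cp)^{r-3}$ points, where $c>0$ is absolute. The exponent is optimal. In particular, Kelly's coplanarity theorem holds for fewer than $cp$ points. We also prove a sharp form of the Rédei–Megyesi–Szőnyi direction theorem in every dimension, which settles a conjecture of Mattheus. Both proofs can be phrased in terms of power sums, which Kim used for perfect Lee codes.

## 1. Introduction

Let $K$ be a field of characteristic $p$, with $p=\infty$ in characteristic zero. The *rank* of a finite set $M\subset\mathbb P(V)$ is the dimension of its linear span. A *line of $M$* is a line containing at least two of its points. We call $M$ a *Sylvester–Gallai (SG) configuration* if every line of $M$ contains at least three of its points.

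### The Sylvester–Gallai problem

Real SG configurations have rank at most 2. Answering a question of Serre, Kelly [Ke] proved that complex ones have rank at most 3. In characteristic $p$ the rank $r$ is unbounded, and the problem is to bound it in terms of $p$ and $n=|M|$. This problem arises in polynomial identity testing [SS] and in the theory of locally correctable codes [BDSS]. The best previous bounds I know are the following.

* Over every field, $n\ge2^r-1$. Saxena and Seshadhri [SS] extended this logarithmic rank bound to higher-dimensional flats.
* Over the prime field $\mathbb F_p$, Bhattacharyya, Dvir, Saraf and Shpilka [BDSS] proved $r\le\operatorname{poly}(p)+O(\log_pn)$. This gives nothing for ranks below a power of $p$.
* Characteristic-zero bounds transfer through the Nullstellensatz when $p$ is extremely large in terms of $n$ [BDWY].

We replace the term $\operatorname{poly}(p)$ by 3, over every field of characteristic $p$.

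**Theorem 1.** *There is an absolute constant $c>0$ such that every SG configuration of rank $r\ge4$, over a field of prime characteristic $p$, has at least $(cp)^{r-3}$ points.*

Together with $n\ge 2^r-1$, this gives
$$r\le3+O(\log_pn)$$
with an absolute implied constant. That constant can be taken to be $1+o(1)$ as $p\to\infty$.

The exponent $r-3$ cannot be increased. For $p\equiv1\pmod3$, let $B\subset\mathbb P^2(\mathbb F_p)$ be the nine-point Hesse configuration. Take all points of $\mathbb P^{r-1}(\mathbb F_p)$ whose first three coordinates either vanish or represent a point of $B$. This is an SG configuration of rank $r$ with fewer than $10p^{r-3}$ points. For arbitrary $p$, the same construction over three points of $\mathbb P^1$ has fewer than $4p^{r-2}$ points.

We also obtain a fractional version. In characteristic zero the bound $O(1/\delta)$ is due to Dvir, Saraf and Wigderson [DSW], with a better constant in [DGOS]. The new feature is that $p$ need only be linear in $n$.

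**Theorem 2.** *Let $|M|=n$, $0<\delta\le1$ and $p\ge11n/\delta$. Suppose that for each $u\in M$, at least $\delta n$ other points of $M$ lie on lines through $u$ containing three or more points of $M$. Then $M$ has rank at most $10/\delta$.*

### The direction problem

For $A\subset K^d$, let $D(A)$ be the set of directions of lines joining two points of $A$. Rédei and Megyesi [Ré] (for $n=p$) and Szőnyi [Sz] proved that $n\le p$ noncollinear points of $\mathbb F_p^2$ determine at least $(n+3)/2$ directions. Mattheus conjectured that $p$ noncoplanar points of $\mathbb F_p^3$ determine at least $p+1$ directions; see [DLZ, §1]. The version with $p+2$ appears as an unproved hypothesis in [KMNS, §7].

**Theorem 3.** *If $A$ affinely spans $K^d$, $d\ge2$, and $|A|=n\le p$, then*
$$|D(A)|\ge\frac{(d-1)(n+1)}2+1 .$$

For $d=3$ and $n=p$ this gives $p+2$. The bound is sharp in every dimension. If $K$ contains $m$ distinct $m$-th roots of unity, take the origin together with these roots on each coordinate axis. Then $n=dm+1$ and $|D(A)|=d+m\binom d2$, which is equality.

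Over $\mathbb R$, the conjectured leading term is $(d-1)n$. This is known for $d=2,3$ [Un, PPS], and Alon and Pinchasi [AP] proved $\Omega(dn)$ in general. Theorem 3 gives half the conjectured leading term for all $d$. It does not settle the real conjecture.

### Method

Kim [Ki] shows that a tiling forces power sums to vanish outside an additively closed set of exponents. Newton's identities, applied at indices below $p$, then contradict the nonvanishing of a single coefficient.

We work with weighted power sums of a moving projection of the point set. In Section 2, collinearities force a long run of these power sums to vanish. Newton's identities come from logarithmic differentiation, and we use its vector analogue, the Wronskian, as in Cartan's second main theorem. Only exponents in $p\mathbb N$ survive. In Section 6, the exceptional exponents are closed under addition within a range, and a nonzero determinant turns this into a count of directions.

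Extending $K$ changes none of the statements, so we assume that $K$ is infinite.

## 2. Collinearities force power sums to vanish

Let $m_\ell$ be the number of points of $M$ on $\ell$, and put
$$T(M)=\sum_\ell m_\ell(m_\ell-2),$$
summed over the lines of $M$. Equivalently, each ordered pair of distinct points on an $m$-point line contributes $(m-2)/(m-1)$ to $T(M)$.

**Proposition 4.** *Let $|M|=n\ge1$, let $w$ be a positive integer with $wn\le p$, and put*
$$E=w\Bigl(1+\frac{T(M)}{2n}\Bigr).$$
*Suppose $E\ge n$. Then for some $1\le\rho\le\operatorname{rank}M$, there is a subset of $M$ of rank at most $\rho$ with at least $\rho E/(w+\rho-1)$ points.*

**Proof.** Assume that $M$ spans $V$. Choose a linear form $x$ that vanishes at no point of $M$ and at no intersection point of two lines of $M$. Represent the points by vectors $v_i$ with $x(v_i)=1$. In this affine chart the lines $\ell$ have pairwise nonproportional direction vectors $d_\ell$.

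Choose linear forms $y,z$ such that $z(d_\ell)\ne0$ and the numbers $s_\ell=-y(d_\ell)/z(d_\ell)$ are distinct. Work over $K'=K(s)$ and put
$$t_i=y(v_i)+s\,z(v_i).$$
The $t_i$ are distinct, but those belonging to $\ell$ coincide at $s=s_\ell$.

*Step 1: the power sums.* For $\gamma=(\gamma_{ij})\in (K')^{nw}$, with $1\le i\le n$ and $0\le j<w$, define
$$S_k(\gamma)=\sum_{i,j}\gamma_{ij}\binom kj t_i^{k-j}v_i .$$
Their generating function is
$$\theta_\gamma(X)=\sum_{k\ge0}S_k(\gamma)X^{-k-1}=\sum_{i,j}\frac{\gamma_{ij}v_i}{(X-t_i)^{j+1}},$$
which is nonzero when $\gamma\ne0$.

Let $N_k=\{\gamma:S_0=\dots=S_{k-1}=0\}$. Let $e$ be least with $N_e=0$, and put $a_k=\dim N_k/N_{k+1}$. Thus $\sum_{k<e}a_k=wn$.

If $S_0(\gamma)=0$, then $X\theta_\gamma$ is again of the form $\theta_{\gamma'}$. Multiplication by $X$ therefore injects $N_{k+1}/N_{k+2}$ into $N_k/N_{k+1}$. So the $a_k$ are nonincreasing, and
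$$\sum_{k<e}ka_k\le wn(e-1)/2 .$$

For each $k<e$, choose $a_k$ coordinates of $S_k$ that cut out $N_{k+1}$ inside $N_k$. These $wn$ linear forms in $\gamma$ are independent. Let $\Delta(s)\in K[s]\setminus\{0\}$ be their determinant. An entry from $S_k$ in column $(i,j)$ has degree at most $k-j$. Hence
$$\deg\Delta\le\frac{wn(e-1)}2-\frac{nw(w-1)}2=\frac{wn(e-w)}2. \tag{1}$$

*Step 2: each line gives a zero of $\Delta$.* Fix an $m$-point line $\ell$ and put $\varepsilon=s-s_\ell$. For its points, $t_i=\tau+\varepsilon z(v_i)$ with a common $\tau\in K$. The binomial theorem gives
$$\binom kj t_i^{k-j}=\sum_{h\ge j}\varepsilon^{h-j}\binom hj z(v_i)^{h-j}\cdot\binom kh\tau^{k-h}.$$
These $v_i$ lie in a two-dimensional space. Thus column $(i,j)$ is a sum over $h\ge j$ of $\varepsilon^{h-j}$ times a $K$-linear combination of two constant columns $C_{h,1},C_{h,2}$. These two columns do not depend on $(i,j)$.

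Expand $\Delta$ multilinearly in the $mw$ columns belonging to $\ell$. A nonzero term uses each $h$ at most twice. The sum of its $mw$ values of $h$ is therefore at least
$$0+0+1+1+\cdots\ \ge\ (mw)^2/4-mw/2.$$
The sum of the values of $j$ is $mw(w-1)/2$. So $\Delta$ vanishes at $s_\ell$ to order at least $w^2m(m-2)/4$. Summing over $\ell$ and comparing with (1) gives
$$e\ge E. \tag{2}$$

*Step 3: differentiation.* Take $0\ne\gamma\in N_{e-1}$ and put $\theta=\theta_\gamma$. It vanishes to order at least $e$ at $X=\infty$, and so do its derivatives in $X$. Let $\rho\ge1$ be maximal with
$$\omega=\theta\wedge\theta'\wedge\dots\wedge\theta^{(\rho-1)}\ne0 .$$
Then $\theta^{(\rho)}$ is a $K'(X)$-linear combination of the earlier derivatives, so $\omega'$ is a scalar multiple of $\omega$. All ratios of coordinates of $\omega$ therefore have derivative zero. Hence
$$\omega=g\,\Omega,$$
where $g\in K'(X)$ and the coordinates of $\Omega$ lie in $K'[X^p]$ and have no common factor. In characteristic zero, $\Omega$ is constant.

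The only finite poles of $\theta$ are among the $t_i$. The polar part of $\theta^{(a)}$ at $t_i$ is a multiple of $v_i$ and has order at most $w+a$. Since $v_i\wedge v_i=0$, the pole of $\omega$ at $t_i$ has order at most $w+\rho-1$, and $\omega\wedge v_i$ is regular there.

Let $I$ be the set of $i$ for which $g$ has a pole at $t_i$. Then $\Omega(t_i)\wedge v_i=0$ for $i\in I$. Since $\omega$ vanishes to order at least $\rho e$ at infinity,
$$0\le\deg\Omega\le(w+\rho-1)|I|-\rho e. \tag{3}$$
As $e\ge E\ge n$, the right side is at most $(w-1)n<p$. So $\Omega$ is a nonzero constant $\rho$-vector. The vectors $v$ with $\Omega\wedge v=0$ form a space of dimension at most $\rho$, so $\{v_i:i\in I\}$ has rank at most $\rho$. Finally, (2) and (3) give the bound on $|I|$. ∎

**Corollary 5.** *Let $M$ have $n$ points and rank $r$. Suppose that every subset of rank $\rho$ has at most $\rho n/r$ points. If $w$ is a positive integer with $wn\le p$, then*
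$$T(M)+2n\le\frac2r\Bigl(1+\frac{r-1}w\Bigr)n^2 .$$

**Proof.** The claim is that $E\le(w+r-1)n/r$. This is clear if $E<n$. Otherwise Proposition 4 gives $\rho E/(w+\rho-1)\le\rho n/r$ for some $\rho\le r$. ∎

For $K=\mathbb C$, $r=3$ and $w\to\infty$, this recovers Langer's inequality [La]. Steps 1 and 2 are an elementary counterpart of the Bogomolov-type inequalities applied to line arrangements by Panov [Pa].

**Corollary 6.** *A noncollinear set $M$ has a point lying on at least $\frac14\min(|M|,\lfloor p/16\rfloor)$ lines of $M$.*

**Proof.** Let $s$ be this minimum; we may assume $s\ge3$. If a line contains more than $2s/3$ points, take any point of $M$ off that line.

Otherwise choose $s$ points and project them generically to a plane, preserving noncollinearity of triples. Corollary 5 with $r=3$ and $w=16$ gives $T+2s\le3s^2/4$. Hence $\sum_\ell m_\ell=s(s-1)-T\ge s^2/4$, and some point lies on at least $s/4$ lines. ∎

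## 3. Kelly's theorem in characteristic p

A *flat* of $M$ is its intersection with a projective subspace. For a flat $F$, let $M/F$ be the image of $M\setminus F$ under projection from the span of $F$.

**Lemma 7.** *Let $M$ be an SG configuration of rank $r$.*

*(a) Every flat $F$ and every projection $M/F$ is an SG configuration.*

*(b) If $F$ is a proper flat, then $|M\setminus F|\ge|F|+1$. Consequently, a flat of rank $\rho$ has at most $2^{\rho-r}|M|$ points.*

*(c) If $r=3$ and $|M|\le p$, then every point of $M$ lies on at least four lines of $M$.*

**Proof.** (a) The claim for flats is immediate. If two points have distinct images in $M/F$, the projection is injective on the line through them, so a third point survives.

(b) Fix $u\in M\setminus F$. The lines joining $u$ to the points of $F$ are distinct, and each contains a further point outside $F$. For the second claim, iterate along a chain of flats.

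(c) This is Kelly's argument [Ke]. By (a), every point $v$ lies on at least three lines. Suppose there are exactly three. Send $v$ to infinity so that they become parallel affine lines. Choose coordinates on them such that three points, one from each, are collinear exactly when their coordinates sum to zero.

The three coordinate sets $Y_1,Y_2,Y_3$ have at least two elements each. They satisfy $Y_i+Y_j\subseteq-Y_k$ whenever $\{i,j,k\}=\{1,2,3\}$. So they have equal size, and $Y_1+y=-Y_3$ for every $y\in Y_2$. Thus $Y_1$ is invariant under a nonzero translation. This gives $|M|>|Y_1|\ge p$, a contradiction. ∎

By (b), Corollary 5 applies to SG configurations of ranks 3 and 4.

Fix a vector $v$ representing a point of $M$. Suppose the line joining $v$ to another point has exactly three points of $M$. That point has a unique representative $x$ for which $v+x$ represents the third point. Call this representative *$v$-normalized*.

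**Lemma 8.** *Let $p\ge9$, and let $\Pi$ be an SG configuration of rank 3 with nine points. Then $\Pi$ has twelve lines, each with three points. If $v\in\Pi$, and $x,y,z$ are the $v$-normalized points of a line missing $v$, then*
$$z=\alpha x+\beta y,\qquad\alpha+\beta=\alpha\beta=1 .$$

**Proof.** By Lemma 7(c), each point lies on at least four lines, each containing at least two of the other eight points. So $\Pi$ is a Steiner triple system on nine points. It is therefore isomorphic, as an incidence structure, to the affine plane over $\mathbb F_3$.

Label $v,x,y,z$ by $(0,0),(1,0),(0,1),(2,2)$, and write $z=\alpha x+\beta y$ with $\alpha\beta\ne0$. The points $v+x,v+y,v+z$ have labels $(2,0),(0,2),(1,1)$, so they are collinear. This gives $\alpha+\beta=1$.

The point labelled $(1,2)$ lies on the three lines
$$\langle y,v+x\rangle,\qquad\langle x,v+z\rangle,\qquad\langle z,v+y\rangle .$$
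The first two meet at $v+x+\beta y$. This point lies on the third only if $\beta=1+\beta/\alpha$, that is, $\alpha\beta=\alpha+\beta$. ∎

**Proposition 9.** *There is an absolute $c_1>0$ such that every SG configuration of rank 4 in prime characteristic $p$ has at least $c_1p$ points.*

**Proof.** Otherwise there is a sequence of such configurations $M$ with $n/p\to0$. We use asymptotic notation along this sequence and take $w=\lfloor p/n\rfloor\to\infty$. By Lemma 7(b) we may assume $p\ge n\ge15$.

*Step 1: almost all pairs lie on three-point lines.* Let $b$ count the ordered pairs of distinct points on lines with at least four points. Corollary 5 gives
$$\frac{n(n-1)}2+\frac b6+2n\le T(M)+2n\le\Bigl(\frac12+o(1)\Bigr)n^2 .$$
Thus $3n/2+b/6=o(n^2)$. In particular, $n\to\infty$ and $b=o(n^2)$.

*Step 2: almost all triples span nine-point planes.* By Step 1, for all but $o(n)$ points $v$, only $o(n)$ points lie on lines through $v$ with four or more points. Fix such a $v$; the following estimates are uniform in $v$.

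The configuration $M/v$ has rank 3 and $n'=(\frac12+o(1))n$ points. All but $o(n)$ of them are images of three-point lines. Call the others *exceptional*.

By Lemma 7(c), applied to the planes through $v$, every line of $M/v$ has at least four points. So each ordered pair contributes at least $2/3$ to $T(M/v)$, and at least $3/4$ if its line has five or more points. But Corollary 5 gives $T(M/v)\le(\frac23+o(1))n'^2$. Hence all but $o(n^2)$ pairs of $M/v$ lie on four-point lines.

Only $o(n^2)$ lines contain an exceptional point. A four-point line with no exceptional point is the image of a plane containing exactly $1+4\cdot2=9$ points of $M$. Summing over $v$, all but $o(n^3)$ triples of $M$ span a nine-point plane.

*Step 3: choosing a plane and a point.* Call a line $\ell$ of $M$ *good* if all but at most $n/20$ points of $M$ span a nine-point plane with $\ell$. By Step 2, only $o(n^2)$ lines are not good. Each lies in at most $n$ planes spanned by $M$.

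There are at least $(1-o(1))n^3/9^3$ nine-point planes. So some nine-point plane $\Pi$ has twelve good lines. Since $12n/20+9<n$ for large $n$, there is a point $v\in M\setminus\Pi$ that spans a nine-point plane with every line of $\Pi$.

*Step 4: contradiction.* Represent all points of $\Pi$ by their $v$-normalized vectors. For distinct $u,x\in\Pi$, Lemma 8 shows that the third point on their line is $\alpha u+\beta x$ with $\alpha+\beta=\alpha\beta=1$. Put $\lambda(u,x)=\beta/\alpha$. Then
$$\lambda(u,x)^2+\lambda(u,x)+1=0,\qquad\lambda(x,u)=\lambda(u,x)^{-1}, \tag{4}$$
and $\lambda(u,x)\,x$ is the $u$-normalized representative of $x$.

Let $u,x,y\in\Pi$ be noncollinear. Let $z=\alpha x+\beta y$ be the third point on the line $xy$, so that $\alpha+\beta=1$ and $\alpha\beta\ne0$. Lemma 8, applied inside $\Pi$ with centre $u$, gives
$$\frac1{\lambda(u,z)}=\frac\alpha{\lambda(u,x)}+\frac\beta{\lambda(u,y)} .$$
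By (4), two of these three values of $\lambda$ are equal. The equation then forces all three to be equal. So $\lambda(u,x)=\lambda(u,y)$ for every noncollinear triple.

Write $\lambda$ for this value on one such triple. Applying the same conclusion at $x$ and at $y$ gives
$$\lambda(x,y)=\lambda(x,u)=\lambda^{-1},\qquad\lambda(y,x)=\lambda(y,u)=\lambda^{-1}.$$
By (4), both $\lambda^2=1$ and $\lambda^2+\lambda+1=0$. This forces $p=3$, a contradiction. ∎

## 4. Proof of Theorem 1

We take $c\le1/16$, so we may assume $p\ge16$.

First, every SG configuration $H$ of rank at least 4 has a flat $Y$ such that $H/Y$ is a line with at least $c_2p$ points, where $c_2>0$ is absolute. Indeed, project $H$ from a flat down to rank 4. The image has at least $c_1p$ points by Proposition 9. Then project twice more, each time from a point supplied by Corollary 6.

Put $c=\min(1/16,c_1/2,c_2/2)$. We prove the following stronger statement by induction on $r\ge4$:

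*If $M$ is an SG configuration of rank $r$ and $H$ is any flat of rank $r-1$, then $|M\setminus H|\ge(cp)^{r-3}$.*

For $r=4$ this follows from Proposition 9 and Lemma 7(b).

Let $r\ge5$. Choose $Y\subset H$ so that $L=H/Y$ is a line with $l\ge c_2p$ points. Then $M/Y$ has rank 3. The set $A=(M/Y)\setminus L$ has $a>l$ points by Lemma 7(b).

Let $q$ be the largest number of lines of $M/Y$, other than $L$, through a point of $L$. By Cauchy–Schwarz, each point of $L$ is collinear with at least $a^2/q-a$ ordered pairs of distinct points of $A$. No pair is counted for two points of $L$. Therefore $l(a^2/q-a)\le a^2$, which gives
$$\frac1q\le\frac1l+\frac1a\le\frac2l .$$
Thus $q\ge cp$.

A point of $L$ attaining $q$ corresponds to a flat $F\subset H$ of rank $r-2$. This flat lies in $q$ flats $H_1,\dots,H_q$ of rank $r-1$ other than $H$. The sets $H_j\setminus F$ are disjoint subsets of $M\setminus H$. By induction, each has at least $(cp)^{r-4}$ points. Hence $|M\setminus H|\ge(cp)^{r-3}$. ∎

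## 5. Proof of Theorem 2

Let $W$ be a subspace that is maximal subject to
$$|M\cap\mathbb P(W)|\ge\frac{\delta n}{10}\dim W.$$
The zero subspace satisfies this condition. It suffices to show that $N=M\setminus\mathbb P(W)$ is empty, so suppose it is not.

For $u\in N$, maximality shows that fewer than $\delta n/10$ points of $N$ lie in $W+\langle u\rangle$. Consider a line through $u$ that has at least three points of $M$ and meets $M\cap\mathbb P(W)$. It has exactly one point in $W$, and its other points lie in $N$ and in $W+\langle u\rangle$. Such lines therefore carry fewer than $\delta n/5$ points besides $u$.

So at least $4\delta n/5$ other points lie on lines through $u$ with three or more points of $N$. Hence $T(N)\ge2\delta n|N|/5$.

Apply Proposition 4 to $N$ with $w=\lceil10/\delta\rceil\le11/\delta$. Here $E\ge w\delta n/5\ge2n$. The resulting subset has at most $n$ points, so $2\rho\le w+\rho-1$, that is, $\rho<w$. It therefore has at least $\rho E/(2w)\ge\rho\delta n/10$ points, and rank at most $\rho$. Adding its span to $W$ contradicts maximality. ∎

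## 6. Proof of Theorem 3

Write $A=\{a_1,\dots,a_n\}$ with $a_i=(a_{i1},\dots,a_{id})$. Over $K'=K(y_1,\dots,y_d)$, put $t_i=a_i\cdot y$ and $R(X)=\prod_i(X-t_i)$. Let $P_j\in K'[X]$ be the polynomial of degree less than $n$ with $P_j(t_i)=a_{ij}$ for all $i$. Then
$$\frac{P_j(X)}{R(X)}=\sum_{k\ge0}X^{-k-1}\sum_i\frac{a_{ij}\,t_i^k}{R'(t_i)} .$$
So a linear combination of the $P_j$ has degree $n-1-k$ exactly when its first nonvanishing weighted power sum has exponent $k$. We work with these degrees.

Since $A$ affinely spans $K^d$, the polynomials $1,P_1,\dots,P_d$ are linearly independent over $K'$. Also $\sum_jy_jP_j=X$. The nonzero elements of $\mathcal L=\operatorname{span}_{K'}(P_1,\dots,P_d)$ therefore have exactly $d$ different degrees,
$$1=r_0<r_1<\dots<r_{d-1}\le n-1 .$$

**Lemma 10.** $|D(A)|\ge r_0+\dots+r_{d-1}$.

**Proof.** Let $C$ be the $d\times d$ matrix whose $j$-th row lists the coefficients of $X^{r_0},\dots,X^{r_{d-1}}$ in $P_j$. Every nonzero element of $\mathcal L$ has one of these coefficients nonzero, so $\det C\ne0$.

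By Lagrange's formula, the coefficient of $X^k$ in $P_j$ is homogeneous of degree $-k$ in $y$. Its denominator is a product of forms $v\cdot y$ with $v\in D(A)$. We show that $\det C$ has at most a simple pole along each such form.

A linear change of coordinates multiplies $\det C$ by a nonzero constant, so assume $v=(0,\dots,0,1)$. Let $\mathcal O$ be the localization of $K[y]$ at $(y_d)$. Group the points of $A$ by their first $d-1$ coordinates $b$, and factor $R=\prod_bR_b$ accordingly.

If $a_i$ and $a_{i'}$ lie in different groups, then $t_i-t_{i'}$ is a unit of $\mathcal O$. So the monic polynomials $R_b$ are pairwise comaximal in $\mathcal O[X]$. For $j<d$ we have $P_j\equiv b_j\pmod{R_b}$ for every $b$, and the Chinese remainder theorem gives $P_j\in\mathcal O[X]$. Moreover,
$$y_dP_d=X-\sum_{j<d}y_jP_j\in\mathcal O[X].$$
Hence $y_d\det C\in\mathcal O$, as claimed.

It follows that $\det C\cdot\prod_{v\in D(A)}(v\cdot y)$ is a nonzero polynomial. It is homogeneous of degree $|D(A)|-\sum_jr_j$, so this number is nonnegative. ∎

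**Lemma 11.** *Let $G=\{r_j-1:1\le j\le d-1\}$. If $g,h\in G$ and $g+h\le n-2$, then $g+h\in G$.*

**Proof.** Take $P=\sum_j\mu_jP_j$ of degree $g+1$ and $Q=\sum_j\nu_jP_j$ of degree $h+1$. Let $\partial=\sum_j\nu_j\,\partial/\partial y_j$, acting on polynomials in $X$ through their coefficients. Then $\partial t_i=Q(t_i)$. Applying $\partial$ to $P(t_i)=\sum_j\mu_ja_{ij}$ gives
$$(\partial P)(t_i)+P'(t_i)Q(t_i)=\sum_j(\partial\mu_j)P_j(t_i).$$

Since $0<g+1<p$, the product $P'Q$ has degree exactly $g+h+1\le n-1$. This exceeds the degree of $\partial P$. The two sides above are thus polynomials of degree less than $n$ that agree at $n$ points, so they are equal. Hence $\partial P+P'Q$ is an element of $\mathcal L$ of degree $g+h+1$. ∎

Put $g_j=r_j-1$. For $1\le j\le d-1$ we claim that $g_j+g_{d-j}\ge n-1$. Otherwise, by Lemma 11, the numbers $g_{d-j}+g_1,\dots,g_{d-j}+g_j$ would be $j$ distinct elements of $G$ larger than $g_{d-j}$. There are only $j-1$ such elements.

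Summing over $j$ gives $\sum_{j=1}^{d-1}g_j\ge(d-1)(n-1)/2$. By Lemma 10,
$$|D(A)|\ge d+\frac{(d-1)(n-1)}2=\frac{(d-1)(n+1)}2+1 .\qquad∎$$
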